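\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\Ra}{\mathcal R^\alpha}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[Variational inequalities for multiparameter bases]{Variational inequalities for multiparameter bases\\ and matrix weights}
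\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove L\'epingle's variational inequality in any number of parameters. For every $r>2$, the $r$-variation of the averages of a function, taken over all nested sequences of rectangles that contain a point, is bounded on $L^p$, $1<p<\infty$. More generally, it is bounded on $L^p(W)$ for every multiparameter matrix $\A_p$ weight $W$. The range of $r$ is sharp. This strengthens the strong maximal theorem and its matrix weighted version, due to Vuorinen and to Cruz-Uribe and \c{S}irin. We deduce variational inequalities for product singular integrals, for the ergodic averages of Dunford and Zygmund, and for martingales on product spaces.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove variational inequalities for averages over rectangles, with and without matrix weights. We begin by recalling the maximal inequality that they refine.

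A matrix weight is a measurable function $W$ on $\R^n$ whose values are positive definite, symmetric $d\times d$ matrices. For $f:\R^n\to\R^d$ we set $\|f\|_{L^p(W)}=\|Wf\|_{L^p}$, and we write $\av f_B=\fint_Bf\,dx$. By a basis we will mean a collection $\B$ of nonempty, bounded open sets. For $1<p<\infty$, the class $\A_{p,\B}$ is defined by the condition
\[
[W]_{\A_{p,\B}}=\sup_{B\in\B}\bigg(\fint_B\bigg(\fint_B|W(x)W^{-1}(y)|_{\op}^{p'}\,dy\bigg)^{\frac p{p'}}dx\bigg)^{\frac1p}<\infty .
\]
Given $\alpha=(a_1,\dots,a_j)$ with $a_1+\dots+a_j=n$, the multiparameter basis $\Ra$ consists of the rectangles $Q_1\times\dots\times Q_j$, where $Q_k\subset\R^{a_k}$ is an axis-parallel cube. The following result was proved by Vuorinen~\cite{V} for $j=2$, and by Cruz-Uribe and \c{S}irin~\cite[Theorem~1.12]{CS} in general.

\begin{theorem}\label{thm:max}
Let $1<p<\infty$ and $W\in\A_{p,\Ra}$. The operator
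\[
M_{W,\Ra}g(x)=\sup_{x\in R\in\Ra}\fint_R|W(x)W^{-1}(y)g(y)|\,dy
\]
satisfies $\|M_{W,\Ra}g\|_{L^p}\le C(n,d,p)[W]_{\A_{p,\Ra}}^{jp'}\|g\|_{L^p}$.
\end{theorem}

When $W=1$ this is the strong maximal theorem of Jessen, Marcinkiewicz and Zygmund~\cite{JMZ}. It implies that the averages $\av f_R$ converge as $R$ shrinks to a point, but it gives no information on how much they fluctuate along the way. The fluctuations are measured by the following operator.

\begin{definition}
Given a basis $\B$, a matrix weight $W$ and $1\le r<\infty$, let
\[
V^r_{W,\B}f(x)=\sup\bigg(\sum_{i=1}^m\big|W(x)\big(\av f_{B_i}-\av f_{B_{i-1}}\big)\big|^r\bigg)^{\frac1r},
\]
where the supremum is over all finite sequences $B_0\supset B_1\supset\dots\supset B_m\ni x$ in $\B$.
\end{definition}

In one parameter such operators are well understood. L\'epingle~\cite{L} proved that the $r$-variation of a martingale is bounded on $L^p$ if $r>2$; see also~\cite{PX}. Bourgain~\cite{Bo} brought this inequality into ergodic theory. It was then extended to averages and singular integrals~\cite{CJRW,JKRW,JRW2,JSW}, to scalar weights~\cite{KZ,MTX}, and, for singular integrals, to matrix weights~\cite{DLY}.

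In several parameters, the closest results that we know of restrict the sequence of rectangles. Jones, Rosenblatt and Wierdl~\cite{JRW1,JRW2} work along one nested sequence that is fixed in advance. Mirek, Szarek and Wright~\cite{MSW} prove multiparameter oscillation inequalities, in which the increasing sequence of scales does not depend on $x$; see also~\cite{BMSW}. In $V^r_{W,\Ra}$ the shapes of the rectangles can be chosen anew at each point, and the usual methods break down. The proof of L\'epingle's inequality stops the martingale at its first jump, but in a partially ordered set there is no first jump. Theorem~\ref{thm:max} is proved by iteration, but iteration only controls the variation in one side while the other sides are held fixed. Finally, the standard sparse bounds fail for rectangles~\cite{BCOR}.

Our main result is that the one-parameter theorem nevertheless holds, with the same exponents, in any number of parameters.

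\begin{theorem}\label{thm:main}
Fix a multiparameter basis $\Ra$, $1<p<\infty$ and $2<r<\infty$. Then for every $W\in\A_{p,\Ra}$,
\[
\|V^r_{W,\Ra}f\|_{L^p}\le C\|f\|_{L^p(W)},
\]
where $C$ depends only on $n,d,p,r$ and an upper bound for $[W]_{\A_{p,\Ra}}$.
\end{theorem}

To the best of our knowledge, this is new even for dyadic rectangles in the plane with $d=1$, $W=1$ and $p=2$.

\begin{remark}
Neither hypothesis can be weakened. The inequality fails for $r=2$, since it fails for dyadic martingales in one variable~\cite{JW,Q}. Further, if $f$ is integrable and we let $B_0$ increase to $\R^n$, we see that $V^r_{W,\Ra}f\ge|W\av f_R|\chi_R$ for every $R\in\Ra$. The conclusion therefore implies that the averaging operators are uniformly bounded on $L^p(W)$, and so that $W\in\A_{p,\Ra}$; see~\cite[Section~5]{CS}.
\end{remark}

We will derive Theorem~\ref{thm:main} from an estimate at the critical exponent $r=2$, which holds for a larger basis. For $\kappa>0$, let $\C^\alpha_\kappa$ consist of the products $C_1\times\dots\times C_j$, where $C_k\subset\R^{a_k}$ is bounded, open and convex, and $|C_k|\ge\kappa(\diam C_k)^{a_k}>0$. If $\kappa$ is small, then $\Ra\subset\C^\alpha_\kappa$.

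A \emph{chain of length $N$ at $x$} in a basis $\B$ is a sequence of pairs $(B_i',B_i)$ of sets in $\B$ such that
\[
B_1'\supset B_1\supset B_2'\supset B_2\supset\dots\supset B_N'\supset B_N\ni x .
\]
The inclusions need not be strict. Given a chain, we write $\delta_if=\av f_{B_i}-\av f_{B_i'}$, and we define
\[
S^N_{W,\B}f(x)=\sup\bigg(\sum_i|W(x)\delta_if|^2\bigg)^{\frac12},
\]
where the supremum is over all chains of length at most $N$ at $x$. The maximal inequality bounds this operator with a constant of order $N^{1/2}$. In fact the growth is at most a power of $\log N$.

\begin{theorem}\label{thm:log}
Let $1<p<\infty$, $\kappa>0$ and $W\in\A_{p,\Ra}$. Then for every $N\ge2$,
\[
\|S^N_{W,\C^\alpha_\kappa}f\|_{L^p}\le C(\log N)^{\frac{3j}2}\|f\|_{L^p(W)},
\]
where $C$ depends only on $n,d,p,\kappa$ and an upper bound for $[W]_{\A_{p,\Ra}}$. Consequently, Theorem~\ref{thm:main} holds with $V^r_{W,\C^\alpha_\kappa}$ in place of $V^r_{W,\Ra}$ and a constant that also depends on $\kappa$.
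\end{theorem}

\begin{remark}
We do not claim that the power $3j/2$ is optimal. Let $N_\lambda f(x)$ be the greatest length of a chain at $x$ with $|\delta_if|>\lambda$ for all $i$. In one parameter there is an endpoint estimate, $\|\lambda(N_\lambda f)^{1/2}\|_{L^p}\le C\|f\|_{L^p}$. Theorem~\ref{thm:log} gives this only up to a power of $\log N_\lambda f$, and we do not know whether the logarithm can be removed when $j\ge2$. We also do not track the dependence on the weight. For the scalar strong maximal operator this dependence is already different from that for cubes; see~\cite{Le,OR}.
\end{remark}

\medskip

We give three applications. For a family of vectors $(v_s)$ indexed by a subset of $\R^j$, let $V^r(v_s:s)$ denote the supremum of $(\sum_i|v_{s^i}-v_{s^{i-1}}|^r)^{1/r}$ over all finite sequences $s^0\le s^1\le\cdots$, ordered coordinatewise.

The first application is to singular integrals. For $1\le k\le j$, let $K_k$ be smooth on $\R^{a_k}\setminus\{0\}$, homogeneous of degree $-a_k$, and of mean zero on the unit sphere. For $\epsilon\in(0,\infty)^j$ define
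\[
T_\epsilon f(x)=\int_{|y_1|>\epsilon_1}\cdots\int_{|y_j|>\epsilon_j}K_1(y_1)\cdots K_j(y_j)f(x-y)\,dy .
\]
The basic example is the truncated multiple Hilbert transform.

\begin{theorem}\label{thm:sio}
Let $1<p<\infty$, $2<r<\infty$ and $W\in\A_{p,\Ra}$. Then for all bounded $f$ with compact support,
\[
\|V^r(WT_\epsilon f:\epsilon)\|_{L^p}\le C\|f\|_{L^p(W)} .
\]
\end{theorem}

The other two applications are unweighted. They are quantitative forms of the ergodic theorem of Dunford~\cite{D} and Zygmund~\cite{Z} for commuting transformations, and of Cairoli's martingale convergence theorem~\cite{Ca}.

\begin{corollary}\label{cor:app}
Let $1<p<\infty$ and $2<r<\infty$. The inequality
\[
\|V^r(A_sf:s)\|_{L^p}\le C(j,p,r)\|f\|_{L^p}
\]
holds for each of the following families, indexed by $s\in\{1,2,\dots\}^j$:
\begin{enumerate}
\item $A_sf=(s_1\cdots s_j)^{-1}\sum_{0\le m_k<s_k}f\circ\tau_1^{m_1}\cdots\tau_j^{m_j}$, where $\tau_1,\dots,\tau_j$ are commuting measure preserving transformations of a $\sigma$-finite measure space;
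\item $A_sf=\mathbb E(f\mid\mathcal F^1_{s_1}\otimes\dots\otimes\mathcal F^j_{s_j})$ on a product of $j$ probability spaces, where $(\mathcal F^k_m)_{m\ge1}$ is any filtration on the $k$-th factor.
\end{enumerate}
\end{corollary}

The idea of the proof is as follows. We sort the dyadic rectangles into layers, according to the largest number of successive jumps that occur above them, and we split the Haar expansion of $f$ in the same way. Fix a rectangle $R$. The layers after that of $R$ have mean zero on $R$. The layers before it sum, on $R$, to a combination of functions that each omit one variable, so their contribution can be estimated by induction on the number of parameters. Only polynomially many layers matter, and the Rademacher--Menshov decomposition adds them up at a logarithmic cost.

Several ingredients are borrowed. The layers are bounded by stopping domains, a standard tool for multiparameter martingales; see~\cite{Br,R}. For the Rademacher--Menshov argument in variational estimates, see~\cite{LL}. The passage from martingales to averages follows the scheme of long and short variations in~\cite{JKRW,JRW2,JSW}.

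\medskip

The paper has four further sections. Section~\ref{sec:weights} collects the properties of matrix weights that we need. Section~\ref{sec:dyadic} contains the main argument, which proves Theorem~\ref{thm:log} for dyadic rectangles and $p=2$. In Section~\ref{sec:proof} we pass to convex sets, and then to all $p$ by means of the extrapolation theorem in~\cite{CS}. The applications are proved in Section~\ref{sec:app}.

We write points as $x=(x_1,\dots,x_j)$, $x_k\in\R^{a_k}$. For $J\subset\{1,\dots,j\}$ we let $x_J=(x_k)_{k\in J}$ and $\alpha_J=(a_k)_{k\in J}$. Dyadic cubes are taken to be open, and we disregard the null set formed by their boundaries. The basis of products of dyadic cubes is $\D^\alpha\subset\Ra$. The constants implicit in $\lesssim$ and $\approx$ may depend on $n,d,p,r,\kappa$ and an upper bound for the characteristic of the weight, but never on $N$ or $f$. Empty suprema are zero.

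\section{Multiparameter matrix weights}\label{sec:weights}

In this section we gather some preliminary results. If $W\in\A_{p,\Ra}$, then $|W|_{\op}\in L^p_{\rm loc}$ and $|W^{-1}|_{\op}\in L^{p'}_{\rm loc}$; see~\cite[Section~5]{CS}. In particular, $L^p(W)$ embeds continuously in $L^1_{\rm loc}$. In the next four lemmas we assume that $W\in\A_{2,\Ra}$. By transposition,
\begin{equation}\label{eq:transpose}
|W^{-1}(x)W(y)|_{\op}=|W(y)W^{-1}(x)|_{\op},
\end{equation}
so $W^{-1}\in\A_{2,\Ra}$ with the same characteristic.

\begin{lemma}\label{lem:slice}
Let $\emptyset\ne J\subsetneq\{1,\dots,j\}$. For almost every value $z$ of $x_{J^c}$, the slice $W(\cdot,z)$ is in $\A_{2,\mathcal R^{\alpha_J}}$, with characteristic at most $\sqrt d\,[W]_{\A_{2,\Ra}}$.
\end{lemma}

\begin{proof}
The average over $R\times R$ of the squared Hilbert--Schmidt norm of $W(x)W^{-1}(y)$ equals $\tr(\av{W^2}_R\av{W^{-2}}_R)$. This trace is therefore at most $d[W]^2_{\A_{2,\Ra}}$. Take $R=P\times Q$, where $P\in\mathcal R^{\alpha_J}$ has rational vertices and $Q$ is a cube that shrinks to $z$. By the Lebesgue differentiation theorem, for almost every $z$ the same bound holds for $W(\cdot,z)$ and all such $P$. By continuity it holds for every $P$.
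\end{proof}

\begin{lemma}\label{lem:RH}
There exists $\rho>2$, depending only on $n$, $d$ and an upper bound for $[W]_{\A_{2,\Ra}}$, such that for all $R\in\Ra$ and $v\in\R^d$,
\begin{gather}
\av{|Wv|^\rho}_R^{1/\rho}\lesssim\av{|Wv|^2}_R^{1/2},\label{eq:RH1}\\
\fint_R\fint_R|W(x)W^{-1}(y)|_{\op}^\rho\,dy\,dx\lesssim1.\label{eq:RH2}
\end{gather}
The same is true for $W^{-1}$ and for almost every slice of $W$.
\end{lemma}

\begin{proof}
If $v\ne0$, then $w=|Wv|^2$ satisfies $w(x)/w(y)\le|W(x)W^{-1}(y)|^2_{\op}$. Hence $\av w_R\av{w^{-1}}_R\le[W]^2_{\A_{2,\Ra}}$ for all $R\in\Ra$. Each such $R$ is the image of the unit cube under an affine map that preserves $\Ra$. So \eqref{eq:RH1} follows from the reverse H\"older inequality for scalar $A_2$ weights on cubes~\cite{CF}. The same argument applies to $W^{-1}$.

Now let $A=\av{W^2}_R^{1/2}$. Then $\av{|WA^{-1}|_{\op}^2}_R\le d$, and
\[
\av{|W^{-1}A|^2_{\op}}_R\le\tr(\av{W^2}_R\av{W^{-2}}_R)\lesssim1 .
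\]
If we apply \eqref{eq:RH1} to each column, we get the same bounds with exponent $\rho$. Inequality \eqref{eq:RH2} follows, since $|W(x)W^{-1}(y)|_{\op}\le|W(x)A^{-1}|_{\op}|W^{-1}(y)A|_{\op}$. For the slices, use Lemma~\ref{lem:slice} and decrease $\rho$ if necessary.
\end{proof}

We fix this value of $\rho$. For a scalar function $h$, define
\[
\M_Wh(x)=\sup_{x\in R\in\Ra}\fint_R|W(x)W^{-1}(y)|_{\op}|h(y)|\,dy .
\]
Then for every $x\in R\in\Ra$,
\begin{equation}\label{eq:avg}
|W(x)\av f_R|\le\M_W(|Wf|)(x).
\end{equation}

\begin{lemma}\label{lem:max}
The operators $\M_W$ and $\M_{W^{-1}}$ are bounded on $L^q$ for $q=\rho',2,\rho$.
\end{lemma}

\begin{proof}
Since $q,q'\le\rho$, inequality \eqref{eq:RH2} shows that $W$ and $W^{-1}$ are in $\A_{q,\Ra}$. If $e_1,\dots,e_d$ is the standard basis of $\R^d$, then $\M_Wh\le\sum_mM_{W,\Ra}(he_m)$. Now apply Theorem~\ref{thm:max}.
\end{proof}

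For a dyadic cube $Q$, let $\Delta_Qf=\sum_{Q'}\av f_{Q'}\chi_{Q'}-\av f_Q\chi_Q$, where the sum is over the children of $Q$. For $R=Q_1\times\dots\times Q_j\in\D^\alpha$, let $\Delta_R=\Delta_{Q_1}\cdots\Delta_{Q_j}$, where $\Delta_{Q_k}$ acts in the variable $x_k$. These operators are projections, and $\Delta_R\Delta_{R'}=0$ if $R\ne R'$.

\begin{lemma}\label{lem:haar}
If $f\in L^2(W)$, then $f=\sum_{R\in\D^\alpha}\Delta_Rf$ with unconditional convergence in $L^2(W)$, and
\[
\|f\|^2_{L^2(W)}\approx\sum_{R\in\D^\alpha}\|\Delta_Rf\|^2_{L^2(W)} .
\]
\end{lemma}

\begin{proof}
For $j=1$ this is the theorem of Treil and Volberg~\cite{TV} on the line. In any dimension it follows, by averaging over signs, from the uniform boundedness on $L^2(W)$ of the martingale transforms $\sum_Q\pm\Delta_Q$; see~\cite{NPTV}. For $j>1$, apply the one-parameter result in each variable in turn, using Lemma~\ref{lem:slice} and Fubini's theorem.
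\end{proof}

Finally, we need extrapolation. For cubes it is due to Bownik and Cruz-Uribe~\cite{BC}. The following is the case $p_0=q_0=2$ of~\cite[Theorem~4.1]{CS}, which applies to $\Ra$ by Theorem~\ref{thm:max}.

\begin{theorem}\label{thm:extrap}
Let $\mathcal F$ be a family of pairs $(F,f)$ of measurable $\R^d$-valued functions, and let $\varphi$ be increasing. Suppose that
\[
\|F\|_{L^2(W_0)}\le\varphi([W_0]_{\A_{2,\Ra}})\|f\|_{L^2(W_0)}
\]
for all $W_0\in\A_{2,\Ra}$ and $(F,f)\in\mathcal F$. If $1<p<\infty$ and $W\in\A_{p,\Ra}$, then $\|F\|_{L^p(W)}\le C\|f\|_{L^p(W)}$ for every pair in $\mathcal F$ for which the left side is finite. The constant depends only on $\varphi,n,d,p$ and an upper bound for $[W]_{\A_{p,\Ra}}$.
\end{theorem}

\section{The basis of dyadic rectangles}\label{sec:dyadic}

In this section we prove the central case of Theorem~\ref{thm:log}.

\begin{theorem}\label{thm:dyadic}
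If $W\in\A_{2,\Ra}$ and $N\ge2$, then
\[
\|S^N_{W,\D^\alpha}f\|_{L^2}^2\lesssim(\log N)^{3j}\|f\|^2_{L^2(W)} .
\]
\end{theorem}

We argue by induction on $j$. For the rest of the section we fix $W\in\A_{2,\Ra}$ and assume the theorem for fewer than $j$ parameters. When $j=1$ nothing is assumed.

\subsection*{Layerings}
The next definition takes the place of an increasing sequence of stopping times.

\begin{definition}
A layering of height $L$ is a function $\ell:\D^\alpha\to\{0,1,\dots,L\}$ such that $\ell(R)\ge\ell(R')$ whenever $R\subset R'$. A chain $(R_i',R_i)$ in $\D^\alpha$ is ascending if $\ell(R_i)>\ell(R_i')$ for every $i$.
\end{definition}

Given a layering and $\Lambda\subset[0,L]$, let
\[
P_\Lambda f=\sum_{\ell(S)\in\Lambda}\Delta_Sf .
\]
For $R=Q_1\times\dots\times Q_j$ and $x\in R$, let $E^J_Rh(x)$ be the average of $h$ over $\prod_{k\in J}Q_k$, with the other variables frozen at $x_{J^c}$. Thus $E_R^\emptyset h=h$.

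\begin{lemma}\label{lem:key}
Let $f\in L^2(W)$ and $R\in\D^\alpha$.
\begin{enumerate}
\item If $\Lambda\subset(\ell(R),L]$, then $\av{P_\Lambda f}_R=0$.
\item If $\Lambda\subset[0,\ell(R))$, then for almost every $x\in R$,
\[
\av{P_\Lambda f}_R=\sum_{J\subsetneq\{1,\dots,j\}}(-1)^{j-|J|+1}E^J_RP_\Lambda f(x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:haar}, the series for $P_\Lambda f$ converges in $L^1(R)$. So it is enough to consider one term $\Delta_Sf$, where $S=S_1\times\dots\times S_j$.

If $\ell(S)>\ell(R)$, then $R\not\subset S$. So for some $k$, the cube $S_k$ is either disjoint from $Q_k$ or contained in it. In both cases the integral of $\Delta_Sf$ over $x_k\in Q_k$ is zero. This proves (1).

If $\ell(S)<\ell(R)$, then $S\not\subset R$. So for some $k$, the cube $S_k$ is either disjoint from $Q_k$ or strictly contains it. In both cases the restriction of $\Delta_Sf$ to $R$ does not depend on $x_k$. Therefore,
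\[
\prod_{k=1}^j\big(I-E_R^{\{k\}}\big)\Delta_Sf=0\quad\text{on }R .
\]
If we expand the product, we get (2).
\end{proof}

Define
\[
U_\ell f(x)=\sup\bigg(\sum_i|W(x)\delta_if|^2\bigg)^{\frac12},
\]
where the supremum is over all ascending chains at $x$.

\begin{prop}\label{prop:layer}
For every layering $\ell$ of height $L\ge2$,
\[
\|U_\ell f\|_{L^2}^2\lesssim(\log L)^{3j-1}\|f\|_{L^2(W)}^2,
\]
with a constant independent of $\ell$ and $L$.
\end{prop}

\begin{proof}
Let $\I$ be the family of dyadic intervals of integers, $[2^mb,2^m(b+1))\cap\Z$ with $m,b\ge0$, that are contained in $[0,L]$. They have $\nu=1+\lfloor\log_2L\rfloor$ different lengths. Every interval of integers in $[0,L]$ is a disjoint union of at most $2\nu$ members of $\I$. Every integer lies in at most $\nu$ members, so by Lemma~\ref{lem:haar},
\begin{equation}\label{eq:bessel}
\sum_{\Lambda\in\I}\|P_\Lambda f\|^2_{L^2(W)}\lesssim\nu\|f\|^2_{L^2(W)} .
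\end{equation}

Fix $x$ outside the countably many null sets in Lemma~\ref{lem:key}, and fix an ascending chain $(R_i',R_i)$ at $x$. Put $l_i'=\ell(R_i')$ and $l_i=\ell(R_i)$, so that
\[
l_1'<l_1\le l_2'<l_2\le\cdots .
\]
The chain has length at most $L$, and no integer lies in more than two of the intervals $[l_i',l_i]$. Partition the integers in $[l_i',l_i]$ and in $[0,l_i')$ into families $\I_i\subset\I$ and $\I_i'\subset\I$, respectively, each with at most $2\nu$ members. By Lemma~\ref{lem:key}(1), $\delta_iP_{(l_i,L]}f=0$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
\sum_i|W(x)\delta_if|^2\le4\nu\sum_{\Lambda\in\I}\ \sum_{i:\,\Lambda\in\I_i\cup\I_i'}|W(x)\delta_iP_\Lambda f|^2 .
\end{equation}

Fix $\Lambda\in\I$. It belongs to $\I_i$ for at most two values of $i$. By \eqref{eq:avg}, these contribute at most $8\M_W(|WP_\Lambda f|)(x)^2$ to the inner sum.

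If instead $\Lambda\in\I_i'$, then Lemma~\ref{lem:key}(2) applies to both $R_i'$ and $R_i$. The terms with $J=\emptyset$ cancel, and we get
\[
\delta_iP_\Lambda f=\sum_{\emptyset\ne J\subsetneq\{1,\dots,j\}}(-1)^{j-|J|+1}\big(E^J_{R_i}-E^J_{R_i'}\big)P_\Lambda f(x).
\]
The projection of our chain onto the variables in $J$ is a chain at $x_J$. Let $S^L_Jh(x)$ denote the operator $S^L$ for the basis $\D^{\alpha_J}$ and the weight $W(\cdot,x_{J^c})$, applied to $h(\cdot,x_{J^c})$ and evaluated at $x_J$. Then the indices $i$ with $\Lambda\in\I_i'$ contribute at most $2^j\sum_JS^L_JP_\Lambda f(x)^2$.

Neither bound depends on the chain. It follows from \eqref{eq:split} that, almost everywhere,
\[
(U_\ell f)^2\lesssim\nu\sum_{\Lambda\in\I}\bigg(\M_W(|WP_\Lambda f|)^2+\sum_{\emptyset\ne J\subsetneq\{1,\dots,j\}}(S^L_JP_\Lambda f)^2\bigg).
\]
We integrate, and apply Lemma~\ref{lem:max} to the first term. To the others we apply the induction hypothesis on almost every slice, as we may by Lemma~\ref{lem:slice}. By \eqref{eq:bessel}, the result is at most a constant times $\nu^2(\log L)^{3(j-1)}\|f\|^2_{L^2(W)}$.
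\end{proof}

\subsection*{The layering associated with a function}
When $W=1$ we can let $\ell(R)$ count the successive jumps of size $N^{-1/2}$ above $R$. With a matrix weight the size of a jump depends on the point $x$, while $\ell$ must depend only on the rectangle. We will show that outside an exceptional set this changes the size by at most a power of $N$. This is harmless, since the bound in Proposition~\ref{prop:layer} is logarithmic in $L$.

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
Write $S^N=S^N_{W,\D^\alpha}$, and set
\[
\lambda=N^{-1/2},\qquad K=N^{\frac{\rho}{2(\rho-2)}},\qquad L=\lceil NK^4\rceil .
\]
Then $\log K\approx\log L\approx\log N$, and
\begin{equation}\label{eq:K}
N^{\rho/2}K^{2-\rho}=N^{\rho'/2}K^{\rho'-2}=1 .
\end{equation}
We first prove the weak-type estimate
\begin{equation}\label{eq:weak}
|\{S^Nf>4\}|\lesssim(\log N)^{3j-1}\|f\|^2_{L^2(W)} .
\end{equation}
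By monotone convergence, we may restrict the chains in $S^N$ to rectangles whose side lengths lie in a fixed compact subset of $(0,\infty)$. Call these rectangles admissible.

\medskip

\textbf{Step 1: the exceptional set.}
Let $F=\M_W(|Wf|)$, so that $\|F\|_{L^2}\lesssim\|f\|_{L^2(W)}$. Let $\Omega$ be the union of all $R\in\D^\alpha$ such that $|R\cap\{F>1/K\}|>|R|/2$. By the unweighted strong maximal theorem and Chebyshev's inequality,
\[
|\Omega|\lesssim|\{F>1/K\}|\lesssim K^2\|f\|^2_{L^2(W)} .
\]
Let $F_0=F\chi_{\{F\le1/K\}}$, and define
\[
Z=\{2\M_WF_0>\lambda\}\cup\{\M_W\chi_\Omega>K\}\cup\{\M_{W^{-1}}\chi_\Omega>K\}.
\]
We apply Lemma~\ref{lem:max} with $q=\rho$ to the first set and with $q=2$ to the other two. By \eqref{eq:K},
\begin{equation}\label{eq:Z}
|Z|\lesssim N^{\rho/2}K^{2-\rho}\|F\|_{L^2}^2+K^{-2}|\Omega|\lesssim\|f\|^2_{L^2(W)} .
\end{equation}

We claim that for $R\in\D^\alpha$ and $x,x'\in R\setminus Z$,
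\begin{align}
|W(x)\av f_R|&\le\lambda&&\text{if }R\not\subset\Omega,\label{eq:out}\\
|W(x)W^{-1}(x')|_{\op}&\le K^2&&\text{if }R\subset\Omega.\label{eq:in}
\end{align}
By \eqref{eq:avg}, $|W(x)\av f_R|\le|W(x)W^{-1}(y)|_{\op}F(y)$ for every $y\in R$. If $R\not\subset\Omega$, then $F=F_0$ on at least half of $R$. Averaging over this part of $R$ gives $|W(x)\av f_R|\le2\M_WF_0(x)\le\lambda$, which is \eqref{eq:out}. If $R\subset\Omega$, then by \eqref{eq:transpose},
\[
\fint_R\big(|W(x)W^{-1}(y)|_{\op}+|W(y)W^{-1}(x')|_{\op}\big)\,dy\le2K .
\]
So for some $y$ the sum of the two norms is at most $2K$. Their product is then at most $K^2$, which gives \eqref{eq:in}.

\medskip

\textbf{Step 2: the layering.}
Call a pair $R'\supset R$ of admissible rectangles a \emph{jump} if
\[
|W(x)(\av f_R-\av f_{R'})|>2\lambda\quad\text{for some }x\in R\setminus Z .
\]
For a jump we must have $R\subset\Omega$, since otherwise \eqref{eq:out} would apply to both $R$ and $R'$. Hence, by \eqref{eq:in}, a jump satisfies
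\begin{equation}\label{eq:jump}
|W(x)(\av f_R-\av f_{R'})|>2\lambda K^{-2}\quad\text{for every }x\in R\setminus Z .
\end{equation}

For $R\in\D^\alpha$, let $\ell_0(R)$ be the largest $m\ge0$ for which there are jumps $(R_i',R_i)$ with
\[
R_1'\supset R_1\supset\dots\supset R_m'\supset R_m\supset R .
\]
This number is finite, because the two rectangles in a jump are distinct and there are finitely many admissible side lengths. By its definition, $\ell_0(R)\ge\ell_0(R')$ if $R\subset R'$, and
\begin{equation}\label{eq:step}
\ell_0(R)\ge\ell_0(R')+1\quad\text{if $(R',R)$ is a jump.}
\end{equation}
In particular, $\ell=\min(\ell_0,L)$ is a layering of height $L$.

\medskip

\textbf{Step 3: the weak-type estimate.}
Fix $x\notin Z$ with $U_\ell f(x)\le2$. We will show that $S^Nf(x)\le4$.

Suppose first that $\ell_0(R)=m\ge L$ for some $R\ni x$, and take $m$ jumps as in the definition of $\ell_0(R)$. Since $\ell_0(R_m)\le m$, monotonicity and \eqref{eq:step} force $\ell_0(R_i')=i-1$ and $\ell_0(R_i)=i$ for all $i$. The first $L$ jumps therefore form an ascending chain at $x$. By \eqref{eq:jump}, $U_\ell f(x)>2\lambda K^{-2}L^{1/2}\ge2$, a contradiction.

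Thus $\ell=\ell_0$ on all rectangles that contain $x$. Take any chain of admissible rectangles at $x$, of length at most $N$. By \eqref{eq:step}, the pairs in it that are jumps form an ascending chain. Each of the other pairs satisfies $|W(x)\delta_if|\le2\lambda$. Hence,
\[
S^Nf(x)\le U_\ell f(x)+2\lambda N^{1/2}\le4 .
\]
We have shown that $\{S^Nf>4\}\subset Z\cup\{U_\ell f>2\}$. So \eqref{eq:weak} follows from \eqref{eq:Z} and Proposition~\ref{prop:layer}.

\medskip

\textbf{Step 4: the strong-type estimate.}
The operator $Tg=S^N(W^{-1}g)$ is sublinear, and by \eqref{eq:weak} and homogeneity it is of weak type $(2,2)$. By \eqref{eq:avg}, $Tg\le2N^{1/2}\M_W(|g|)$, so $T$ is bounded on $L^\rho$ and $L^{\rho'}$ with norm $\lesssim N^{1/2}$. Given $t>0$, we split $g$ at the heights $t/K$ and $Kt$ to get
\begin{multline*}
|\{Tg>3t\}|\lesssim\frac{N^{\rho/2}}{t^\rho}\int_{\{|g|\le t/K\}}|g|^\rho\,dx\\
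+\frac{(\log N)^{3j-1}}{t^2}\int_{\{t/K<|g|\le Kt\}}|g|^2\,dx
+\frac{N^{\rho'/2}}{t^{\rho'}}\int_{\{|g|>Kt\}}|g|^{\rho'}\,dx .
\end{multline*}
If we multiply by $t$ and integrate, we obtain
\[
\|Tg\|_{L^2}^2\lesssim\Big(N^{\rho/2}K^{2-\rho}+(\log N)^{3j-1}\log K+N^{\rho'/2}K^{\rho'-2}\Big)\|g\|_{L^2}^2 .
\]
By \eqref{eq:K}, this completes the induction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:log}}\label{sec:proof}

We begin with a reduction, which also settles all questions of measurability. Fix $f$. For each chain, the function
\[
(x,A)\mapsto\chi_{B_N}(x)\Big(\sum_i|A\delta_if|^2\Big)^{\frac12}
\]
is lower semicontinuous on $\R^n\times\R^{d\times d}$. By Lindel\"of's theorem, the supremum of these functions equals the supremum of countably many of them. The same is true for $V^r$. So by monotone convergence it is enough to estimate $S^N_{W,\B}$ for a finite basis $\B\subset\C^\alpha_\kappa$, with constants independent of $\B$. Fix such a basis, and let $\beta=(\log N)^{3j/2}$.

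\subsection*{The case $p=2$}
Let $W\in\A_{2,\Ra}$. Given $C=C_1\times\dots\times C_j\in\B$ and $x\in C$, define $s_k(C)\in\Z$ by
\[
2^{s_k(C)}\le\diam C_k<2^{s_k(C)+1}.
\]
Let $Q_k$ be the dyadic cube of side length $2^{s_k(C)}$ that contains $x_k$, and write
\[
\frac{\chi_{C_k}}{|C_k|}=\frac{\chi_{Q_k}}{|Q_k|}+\psi_k .
\]
If we multiply these identities, we get $\av f_C=\sum_{J\subset\{1,\dots,j\}}T^J_Cf(x)$, where
\[
T^J_Cf(x)=\int\Psi_C(y)\av{f(y,\cdot)}_{Q(C)}\,dy,\qquad
\Psi_C(y)=\prod_{k\in J}\psi_k(y_k),\qquad Q(C)=\prod_{k\notin J}Q_k .
\]
Here $y$ ranges over the variables in $J$, and the average is taken in the remaining variables. Along a chain at $x$, the integers $s_k$ do not increase and the cubes $Q_k$ are nested. The contribution of $J=\emptyset$ to $S^N_{W,\B}f$ is therefore at most $S^N_{W,\D^\alpha}f$, which is controlled by Theorem~\ref{thm:dyadic}.

Now fix $J\ne\emptyset$ and write $T_C=T_C^J$. We call $(s_k(C))_{k\in J}$ the scale of $C$. For $s\in\Z^J$, let
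\[
X_sf(x)=\sup_C|W(x)T_Cf(x)|+\sup\bigg(\sum_i\big|W(x)(T_{B_i}-T_{B_i'})f(x)\big|^2\bigg)^{\frac12}.
\]
The first supremum is over the sets $C\ni x$ of scale $s$. The second is over the chains at $x$ of length at most $N$, all of whose sets have scale $s$.

In an arbitrary chain, consider the pairs whose two sets have different scales. Among these pairs a given scale occurs at most once for $B_i'$ and at most once for $B_i$. The remaining pairs can be grouped by scale. Hence, for every chain at $x$ of length at most $N$,
\[
\sum_i\big|W(x)(T_{B_i}-T_{B_i'})f(x)\big|^2\le5\sum_{s\in\Z^J}X_sf(x)^2 .
\]
So it remains to show that
\begin{equation}\label{eq:short}
\sum_{s\in\Z^J}\|X_sf\|^2_{L^2}\lesssim\beta^2\|f\|^2_{L^2(W)} .
\end{equation}

For $s\in\Z^J$, let $D_sf$ be the sum of $\Delta_Rf$ over those $R\in\D^\alpha$ whose $k$-th factor has side length $2^{s_k+1}$ for every $k\in J$. As a function of $x_k$, $k\in J$, it is constant on dyadic cubes of side length $2^{s_k}$, and it has mean zero on those of side length $2^{s_k+1}$.

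\begin{lemma}\label{lem:decay}
There exists $\gamma>0$, depending only on $\rho$, such that for all $s,t\in\Z^J$,
\[
\|X_sD_{s+t}f\|_{L^2}\lesssim\beta\,2^{-\gamma|t|}\|D_{s+t}f\|_{L^2(W)},\qquad|t|=\max_{k\in J}|t_k| .
\]
\end{lemma}

This implies \eqref{eq:short}. Indeed, by Lemma~\ref{lem:haar} we have $f=\sum_tD_{s+t}f$ in $L^1_{\rm loc}$, and so $X_sf\le\sum_tX_sD_{s+t}f$. By Minkowski's inequality and Lemma~\ref{lem:haar} again,
\[
\Big(\sum_s\|X_sf\|_{L^2}^2\Big)^{\frac12}
\lesssim\beta\sum_t2^{-\gamma|t|}\Big(\sum_s\|D_{s+t}f\|_{L^2(W)}^2\Big)^{\frac12}\lesssim\beta\|f\|_{L^2(W)} .
\]

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Let $h=D_{s+t}f$, and write $x=(u,z)$ with $u=x_J$ and $z=x_{J^c}$. Define
\[
H(y,\cdot)=\M_{W(y,\cdot)}\big(|Wh|(y,\cdot)\big)+S^N_{W(y,\cdot),\D^{\alpha_{J^c}}}\big(h(y,\cdot)\big),
\]
where both operators act in $z$. If $J^c=\emptyset$, there is no variable $z$ and we let $H=|Wh|$. By Lemmas~\ref{lem:slice} and~\ref{lem:max} and Theorem~\ref{thm:dyadic}, for almost every $y$,
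\begin{equation}\label{eq:H}
\int H(y,z)^2\,dz\lesssim\beta^2\int|W(y,z)h(y,z)|^2\,dz .
\end{equation}

Let $P=\prod_{k\in J}Q_k$ be the dyadic rectangle with side lengths $2^{s_k}$ that contains $u$, and let $P^*=\prod_{k\in J}5Q_k$. Put
\[
G_x(y)=|W(u,z)W^{-1}(y,z)|_{\op}H(y,z),
\]
and define $q\in(1,2)$ by $\frac1q=\frac1\rho+\frac12$. By H\"older's inequality and \eqref{eq:RH2} for the slice $W(\cdot,z)$, for almost every $z$,
\begin{equation}\label{eq:G}
\int_P\av{G_{(u,z)}^q}_{P^*}^{2/q}\,du\lesssim\int_{P^*}H(y,z)^2\,dy .
\end{equation}
For fixed $s$, the rectangles $P^*$ have bounded overlap.

If $C\ni x$ has scale $s$, then $|\Psi_C|\lesssim|P|^{-1}\chi_{P^*}$. Fix a chain as in the definition of $X_s$. Along it, for each $k\in J$, the cube $Q_k$ is fixed, the quantities $\chi_{C_k}(y_k)$ and $|C_k|^{-1}$ are monotone, and $|C_k|\approx|Q_k|$. Therefore,
\begin{equation}\label{eq:BV}
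\sum_i|\Psi_{B_i}-\Psi_{B_i'}|\lesssim|P|^{-1}\chi_{P^*} .
\end{equation}
We write $(T_{B_i}-T_{B_i'})h(x)=\xi_i+\eta_i$, where
\begin{gather*}
\xi_i=\int\Psi_{B_i}(y)b_i(y)\,dy,\qquad b_i(y)=\av{h(y,\cdot)}_{Q(B_i)}-\av{h(y,\cdot)}_{Q(B_i')},\\
\eta_i=\int(\Psi_{B_i}-\Psi_{B_i'})(y)\av{h(y,\cdot)}_{Q(B_i')}\,dy .
\end{gather*}
By the definition of $H$,
\begin{equation}\label{eq:dom}
|W(x)\av{h(y,\cdot)}_{Q(C)}|\le G_x(y),\qquad\Big(\sum_i|W(x)b_i(y)|^2\Big)^{\frac12}\le G_x(y).
\end{equation}
From \eqref{eq:BV} and \eqref{eq:dom} we get
\begin{equation}\label{eq:eta}
\sum_i|W(x)\eta_i|\lesssim\av{G_x}_{P^*} .
\end{equation}
If we use Minkowski's inequality for the terms $\xi_i$, it follows that
\begin{equation}\label{eq:basic}
X_sh(x)\lesssim\av{G_x}_{P^*}\le\av{G_x^q}_{P^*}^{1/q} .
\end{equation}
Together with \eqref{eq:G} and \eqref{eq:H}, this proves the lemma for $t=0$. If $t\ne0$, fix $k\in J$ with $|t_k|=|t|$.

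\medskip

\textbf{Case I: $t_k>0$.}
In the variable $y_k$, the function $h$ is constant on the dyadic cubes of side length $2^{s_k+t_k}$, while $\Psi_C$ has integral zero and is supported in $5Q_k$. So $X_sh(x)=0$ unless $5Q_k$ meets the boundary of one of these larger cubes. Let $\Gamma\subset\R^{a_k}$ be the union of the cubes $5Q_k$ that do. It occupies a fraction $\lesssim2^{-|t|}$ of each larger cube. By \eqref{eq:basic}, \eqref{eq:G} and \eqref{eq:H},
\[
\|X_sh\|_{L^2}^2\lesssim\beta^2\int_{\{x_k\in\Gamma\}}|Wh|^2\,dx\lesssim\beta^22^{-(1-2/\rho)|t|}\|h\|^2_{L^2(W)} .
\]
For the last inequality, fix all variables except $x_k$. On each larger cube $h$ is then a constant vector, so we can apply H\"older's inequality and \eqref{eq:RH1} for the slice of $W$.

\medskip

\textbf{Case II: $t_k<0$.}
In the variable $y_k$, the function $h$ and its averages in $z$ have mean zero on the dyadic cubes of side length $2^{s_k+t_k+1}\le2^{s_k}$. The function $\psi_k$ is constant on each of these cubes, except those that meet $\partial C_k$. Since $C_k$ is convex, the exceptional cubes have total measure $\lesssim2^{-|t|}|Q_k|$. Thus each of the integrals $T_Ch(x)$, $\xi_i$ and $\eta_i$ can be restricted to a subset of $P^*$ of measure $\lesssim2^{-|t|}|P|$. By H\"older's inequality and \eqref{eq:dom},
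\begin{gather*}
|W(x)T_Ch(x)|+|W(x)\eta_i|\lesssim2^{-|t|/q'}\av{G_x^q}_{P^*}^{1/q},\\
|W(x)\xi_i|\lesssim2^{-|t|/q'}\av{|W(x)b_i|^q}_{P^*}^{1/q} .
\end{gather*}
Since $q<2$, Minkowski's inequality and \eqref{eq:dom} give
\[
\Big(\sum_i\av{|W(x)b_i|^q}_{P^*}^{2/q}\Big)^{\frac12}\le\av{G_x^q}_{P^*}^{1/q}.
\]
We bound $\sum_i|W(x)\eta_i|^2$ by the product of $\max_i|W(x)\eta_i|$ and the sum in \eqref{eq:eta}. Altogether,
\[
X_sh(x)\lesssim2^{-|t|/(2q')}\av{G_x^q}_{P^*}^{1/q},
\]
and the lemma follows from \eqref{eq:G} and \eqref{eq:H}.
\end{proof}

We have now proved that for every $W\in\A_{2,\Ra}$,
\begin{equation}\label{eq:p2}
\|S^N_{W,\B}f\|_{L^2}\lesssim\beta\|f\|_{L^2(W)} .
\end{equation}

\subsection*{Extrapolation}
Let $\mathcal F$ be the family of pairs $(\beta^{-1}F,f)$ such that $f$ is locally integrable, $F$ is measurable, and for each $x$ either $F(x)=0$ or
\[
F(x)=\sum_ic_i\,\delta_if,\qquad\sum_ic_i^2\le1,
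\]
for some chain at $x$ in $\B$ of length at most $N$. The chain and the numbers $c_i$ may depend on $x$. By the Cauchy--Schwarz inequality, $|W_0F|\le S^N_{W_0,\B}f$ for every matrix weight $W_0$. So by \eqref{eq:p2}, the hypothesis of Theorem~\ref{thm:extrap} holds with $\varphi$ independent of $N$ and $\B$.

Now fix $W\in\A_{p,\Ra}$ and $f\in L^p(W)$. There are only finitely many chains. So where $S^N_{W,\B}f(x)>0$ we can choose, measurably in $x$, a chain and an index $m\le d$ such that
\[
\sum_i\big(W(x)\delta_if\cdot e_m\big)^2\ge d^{-1}S^N_{W,\B}f(x)^2 .
\]
Let $(c_i)$ be the unit vector in the direction of $(W(x)\delta_if\cdot e_m)_i$, and let $F=0$ elsewhere. Then $|WF|\ge d^{-1/2}S^N_{W,\B}f$. Moreover, $F$ is bounded and has bounded support, so $F\in L^p(W)$. By Theorem~\ref{thm:extrap},
\[
\|S^N_{W,\B}f\|_{L^p}\lesssim\|F\|_{L^p(W)}\lesssim\beta\|f\|_{L^p(W)} .
\]
This is the first assertion of Theorem~\ref{thm:log}.

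\subsection*{The $r$-variation}
Write $S^N=S^N_{W,\C^\alpha_\kappa}$. Given a nested sequence of sets containing $x$, arrange the numbers $|W(x)(\av f_{B_i}-\av f_{B_{i-1}})|$ in decreasing order, $\sigma_1\ge\sigma_2\ge\cdots$, and extend this sequence by zeros. Any $N$ of the pairs $(B_{i-1},B_i)$ form a chain, so $\sigma_N\le N^{-1/2}S^Nf(x)$. Since $\sum_i\sigma_i^r\le\sum_{m\ge0}2^m\sigma_{2^m}^r$, we get
\[
V^r_{W,\C^\alpha_\kappa}f\le\sum_{m=0}^\infty2^{-m(\frac12-\frac1r)}S^{2^m}f .
\]
We have shown that $\|S^{2^m}f\|_{L^p}\lesssim(m+1)^{3j/2}\|f\|_{L^p(W)}$, so the series converges in $L^p$ when $r>2$. This completes the proof of Theorem~\ref{thm:log}, and with it that of Theorem~\ref{thm:main}. \qed

\section{Singular integrals, ergodic averages and martingales}\label{sec:app}

In this section we prove Theorem~\ref{thm:sio} and Corollary~\ref{cor:app}. For the former we write kernels as superpositions of averages over convex sets.

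Call an open convex set $C\subset\R^a$ \emph{round} if $B(0,t)\subset C\subset B(0,5t)$ for some $t>0$. We say that $\psi\in L^1(\R^a)$ is a \emph{mixture} if
\[
\psi=\int|C_\theta|^{-1}\chi_{C_\theta}\,d\mu(\theta),
\]
where $(C_\theta)$ is a measurable family of round sets and $\mu$ is a finite signed measure. We call $\|\mu\|$ the mass of the mixture.

Suppose that $\psi_k$ is a mixture on $\R^{a_k}$ for each $k$, and let $\Psi_\epsilon(y)=\prod_k\epsilon_k^{-a_k}\psi_k(y_k/\epsilon_k)$. If the strong maximal function of $h$ is finite at $x$, then $\Psi_\epsilon*h(x)$ is an integral of the averages of $h$ over the sets
\[
x-(\epsilon_1C_{\theta_1}\times\dots\times\epsilon_jC_{\theta_j}).
\]
These sets contain $x$, increase with $\epsilon$, and belong to $\C^\alpha_\kappa$ for some $\kappa=\kappa(n)$. By Minkowski's inequality,
\begin{equation}\label{eq:mix}
V^r\big(W(x)(\Psi_\epsilon*h)(x):\epsilon\big)\le\|\mu_1\|\cdots\|\mu_j\|\,V^r_{W,\C^\alpha_\kappa}h(x).
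\end{equation}

\begin{lemma}\label{lem:mix}
If $\psi$ is $C^2$ on the closure of $B=B(0,t)\subset\R^a$, then $\psi\chi_B$ is a mixture with mass at most $C(a)\,t^a\sum_{i=0}^2t^i\|D^i\psi\|_{L^\infty(B)}$.
\end{lemma}

\begin{proof}
By scaling we may assume that $t=1$ and that $|\psi|$, $|\nabla\psi|$ and $|D^2\psi|_{\op}$ are at most $1$. Let $g_0(y)=5-2|y|-|y|^2$ and $g_1=g_0+\psi$. On $B$ both functions are concave, take values in $[1,6]$, and satisfy
\[
g(0)-5|y|\le g(y)\le g(0)-|y| .
\]
Hence the sets $C_\theta=\{y\in B:g(y)>\theta\}$, $0<\theta<g(0)$, are round. Since $g\chi_B=\int_0^{g(0)}\chi_{C_\theta}\,d\theta$, the function $g\chi_B$ is a mixture with mass $\int_Bg\le6|B|$. Finally, $\psi\chi_B=g_1\chi_B-g_0\chi_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sio}]
Let $T^k$ be the principal value operator with kernel $K_k$, acting in $x_k$. The one-variable slices of $W$ are uniformly in $\A_p$ for cubes~\cite[Lemma~6.1]{CS}. A Calder\'on--Zygmund operator is bounded with respect to such a weight, with norm controlled by the characteristic~\cite{CIM,G}. So by Fubini's theorem, $T^k$ is bounded on $L^p(W)$.

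We use the decomposition behind Cotlar's inequality. Fix a smooth function $\phi_k$, supported in $B(0,\frac12)\subset\R^{a_k}$, with integral $1$. Let $\widetilde K_k$ be a smooth function equal to $K_k$ for $|y|\ge1$. Then
\[
K_k\chi_{\{|y|>1\}}=T^k\phi_k+\psi_k,\qquad\psi_k=(\widetilde K_k-T^k\phi_k)-\widetilde K_k\chi_{B(0,1)} .
\]
The function $\widetilde K_k-T^k\phi_k$ is smooth, and by the mean value theorem its derivatives of order $i$ are $O((1+|y|)^{-a_k-1-i})$. By a smooth dyadic partition of unity and Lemma~\ref{lem:mix}, it is a sum over $m\ge0$ of mixtures with mass $O(2^{-m})$. The lemma also applies to $\widetilde K_k\chi_{B(0,1)}$ and to $\phi_k$. Thus $\psi_k$ and $\phi_k$ are mixtures.

Since $K_k$ is homogeneous, we can dilate this decomposition in each variable to get
\[
T_\epsilon f=\sum_{J\subset\{1,\dots,j\}}\Psi^J_\epsilon*\Big(\prod_{k\in J}T^k\Big)f,
\]
where $\Psi^J$ is the product of the functions $\phi_k$, $k\in J$, and $\psi_k$, $k\notin J$. Each term is a convolution of two $L^2$ functions, and so is continuous. Hence the identity holds for all $x$ and $\epsilon$. The theorem now follows from \eqref{eq:mix} and Theorem~\ref{thm:log}.
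\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
We use Theorem~\ref{thm:main} with $\alpha=(1,\dots,1)$, $d=1$ and $W=1$. In both parts we may restrict to $s\in\{1,\dots,M\}^j$ and then let $M\to\infty$.

(1) First consider the coordinate shifts on $\Z^j$. Extend $\phi\in\ell^p(\Z^j)$ to a function equal to $\phi(m)$ on $m+(0,1)^j$. Then $A_s\phi(m)$ is its average over the rectangle $\prod_k(m_k,m_k+s_k)$. These rectangles increase with $s$ and contain $m+(0,1)^j$, so Theorem~\ref{thm:main} gives the inequality on $\Z^j$.

The general case follows by Calder\'on's transference argument~\cite{Cal}. Let $\phi(m)=f(\tau_1^{m_1}\cdots\tau_j^{m_j}\omega)$ for $m\in[0,H+M)^j$, and let $\phi(m)=0$ otherwise. Apply the inequality on $\Z^j$, keep only $m\in[0,H)^j$ on the left, and integrate in $\omega$. This gives
\[
H^j\|V^r(A_sf:s)\|_{L^p}^p\le C^p(H+M)^j\|f\|_{L^p}^p,
\]
and we let $H\to\infty$.

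(2) For fixed $M$, the left side depends continuously on the finitely many functions $A_sf\in L^p$. So we may assume that $f$ is a finite linear combination of products of characteristic functions of sets in the factors. The conditional expectations of these characteristic functions can be approximated uniformly by those with respect to increasing finite subalgebras of the $\mathcal F^k_m$. We add one more finite algebra at the end, so that $f$ is measurable. Each factor is then a finite tree with transition probabilities. By continuity we may assume that these are all multiples of $2^{-b}$ for some $b$.

Define a map $\pi_k$ from $(0,1)$ to the leaves of the $k$-th tree by using the $m$-th block of $b$ binary digits to make the $m$-th transition. Then $\pi=(\pi_1,\dots,\pi_j)$ is measure preserving. Moreover, $(A_sf)(\pi(x))$ is the average of $f\circ\pi$ over the dyadic rectangle with side lengths $2^{-bs_k}$ that contains $x$. The desired inequality follows from Theorem~\ref{thm:main}.
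\end{proof}

\end{document}
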